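\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}
\newcommand{\eps}{\varepsilon}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1.}}

\begin{document}

\title[Exponential mixing in finite smoothness]{Open and dense exponential mixing for Axiom A flows of finite smoothness}
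\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r\ge3$ be an integer. We show that the $\cC^r$ Axiom~A flows which mix exponentially for every Gibbs measure contain a $\cC^r$-open and dense set if and only if the manifold has dimension three. In dimension three any $r>2$ suffices. In each dimension $d\ge4$, and for each integer $r\geq2$, we construct an open set of flows with a solenoidal attractor in which exponential mixing fails densely.
\end{abstract}

\maketitle

\section{Introduction}

The orbit structure of an Axiom~A flow survives perturbation, but its rate of mixing depends on finer information. Let $M$ be a closed Riemannian manifold of dimension $d\ge3$. Let $\cA^r(M)$ be the open set of $\cC^r$ vector fields whose flow $X^t$ satisfies Axiom~A and has no cycles. A basic set $\Lambda$ is \emph{non-trivial} if it is not a single orbit, and a \emph{Gibbs measure} is the equilibrium state of a H\"older potential on such a set. The SRB measure of an attractor is an example. A Gibbs measure $\mu$ \emph{mixes exponentially} if for each $\alpha\in(0,1)$ there are $C,\gamma>0$ such that
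\[
\rho_{g_1,g_2}(t):=\int g_1\circ X^t\cdot g_2\,d\mu-\int g_1\,d\mu\int g_2\,d\mu
\]
is bounded in modulus by $C\|g_1\|_{\cC^\alpha}\|g_2\|_{\cC^\alpha}e^{-\gamma t}$ for all $t\ge0$. We write $\cE^r(M)$ for the set of $X\in\cA^r(M)$ all of whose Gibbs measures mix exponentially.

Ruelle~\cite{Ru} and Pollicott~\cite{Po} showed that mixing can be slow. Dolgopyat~\cite{Do98} obtained exponential mixing for Anosov flows with $\cC^1$ jointly nonintegrable foliations. Liverani~\cite{Li} treated contact Anosov flows, and Stoyanov~\cite{St} treated basic sets under regularity hypotheses. Superpolynomial mixing of all Gibbs measures is prevalent~\cite{Do98b}, and by Field, Melbourne and T\"or\"ok~\cite{FMT} it holds on a $\cC^2$-open and $\cC^r$-dense set. Dolgopyat conjectured~\cite[Conjecture~1]{Do00} that exponential mixing also holds on a $\cC^r$-open and dense set of Axiom~A flows, for any $r>1$. We read this, like the results just quoted, as a statement about all Gibbs measures.

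Ara\'ujo, Butterley and Varandas~\cite{ABV} constructed on every $M$ a $\cC^1$-open set of $\cC^3$ fields having an attractor whose SRB measure mixes exponentially, and they raised the conjecture again. Their examples have one unstable direction and a $\cC^2$ stable foliation. The extensions in~\cite{AM,BW,DV,MV} still require the stable foliation, or its holonomies, to be better than $\cC^1$. For Anosov flows in dimension three this requirement has been removed. Tsujii~\cite{Ts} proved exponential mixing on an open and dense set of volume preserving flows. Tsujii and Zhang~\cite{TZ} proved it for all Gibbs measures of every mixing flow which is $\cC^\infty$, or $\cC^r$ with $r$ large in terms of its rates of hyperbolicity.

In this paper we decide the conjecture for every integer $r\ge3$ in every dimension.

\section{Results \& Outline of the Proofs}

Our main result is the following dichotomy.

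\begin{maintheorem}\label{thm:A}
Let $M$ be a closed manifold of dimension $d\ge3$ and let $r\ge3$ be an integer. Then $\cE^r(M)$ contains a $\cC^r$-open and dense subset of $\cA^r(M)$ if and only if $d=3$.
\end{maintheorem}

\noindent
It follows at once from two more precise theorems. Given a measure on a basic set with $\dim E^u=1$, let $\chi^u$ be its positive Lyapunov exponent and $-\chi^s$ its largest negative one.

\begin{maintheorem}\label{thm:B}
\begin{enumerate}
\item If $d=3$, $0<\alpha\le1$ and $2+\alpha\le r\le\infty$, then $\cE^r(M)$ contains a $\cC^{2+\alpha}$-open and $\cC^r$-dense subset of $\cA^r(M)$.
\item For any $d\ge3$ and $2\le r\le\infty$ there is a $\cC^r$-open and dense subset of $\cA^r(M)$ on which every Gibbs measure with $\dim E^u=1$ and $\chi^s>\chi^u$ mixes exponentially.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{thm:C}
Let $d\ge4$ and let $r\ge2$ be an integer. There is a non-empty $\cC^r$-open set $\cU\subset\cA^r(M)$ of fields having an attractor with $\dim E^u=1$ such that, for a $\cC^r$-dense set of $X\in\cU$, some Gibbs measure on this attractor does not mix exponentially.
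\end{maintheorem}

In dimension three we thus pass from the open set of $\cC^3$ fields in~\cite{ABV} to an open and dense one, for all basic sets and all Gibbs measures. The openness is now in the $\cC^{2+\alpha}$ topology instead of the $\cC^1$ topology. In higher dimension, Theorem~\ref{thm:B} replaces the uniform domination of~\cite{ABV} by an inequality between two exponents, and Theorem~\ref{thm:C} shows that this inequality cannot be omitted.

Two questions in finite smoothness are not settled here. First, the measure in Theorem~\ref{thm:C} depends on $X$ and is concentrated near a periodic orbit, so we do not decide the conjecture restricted to SRB measures when $d\ge4$. Second, when $r=2$ and $d=3$, Theorem~\ref{thm:B}(2) and time reversal leave out the measures with $\chi^s=\chi^u$. Theorem~\ref{thm:C} says nothing about $r=\infty$.

Section~\ref{sec:crit} recasts Dolgopyat's method~\cite{Do98} as a symbolic criterion which involves only the size of the temporal distance on cylinders. We verify it in Section~\ref{sec:three}. There the temporal distance is studied modulo affine functions, an idea which comes from the templates of~\cite{Ts,TZ}. Leclerc~\cite{Le} has adapted templates to area preserving Axiom~A maps.

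The proof of Theorem~\ref{thm:C} uses two stable directions. Suppose that a horseshoe has a very weak and a very strong stable direction. Then its unstable curves lie on a smooth surface, and its strong stable curves form a smooth family. In Section~\ref{sec:flat} we create a homoclinic orbit which takes the weak direction to the strong one and matches these two structures to order $r$. After a further perturbation, the time spent by an orbit splits almost exactly into a sum at each passage along this homoclinic orbit. Section~\ref{sec:horse} provides horseshoes with arbitrarily small escape rate, and Section~\ref{sec:slow} turns this rate into a bound on the rate of mixing.

Several ingredients of this construction have precedents. The exchange of Oseledets directions goes back to Ma\~n\'e and Bochi~\cite{Boc}; see also~\cite{BV}, and~\cite{GS} for cocycles without large deviation estimates. Tangencies of high order are created, by another mechanism, in~\cite{GTS}. Averaging exponents over rotations is due to Herman~\cite{He} (see also~\cite{AK}), and the horseshoes follow Katok~\cite{Ka}.

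Throughout, $C,c>0$ and $\kappa\in(0,1)$ are constants which may change from line to line, and $S_n$ denotes a Birkhoff sum.

\section{A criterion for exponential mixing}\label{sec:crit}

Let $(\Sigma,\sigma)$ be a two-sided mixing subshift of finite type, $\nu$ a Gibbs measure on it and $\tau>0$ a H\"older function. For a finite word $w$, pasts $a,a'$ which may precede it and futures $c,c'$ which may follow it, put
\[
\Delta_w(a,a';c,c')=\sum_{k\in\bZ}\big[\tau\sigma^k(awc)-\tau\sigma^k(awc')-\tau\sigma^k(a'wc)+\tau\sigma^k(a'wc')\big].
\]
Let $D(w)=\sup|\Delta_w|$. This number is unchanged when a coboundary is added to $\tau$, and does not increase when $w$ is extended. Given $K$ and $\kappa$, we call $w$ \emph{$\rho$-active} if, for all finite words $a$ and $c$,
\[
\rho/K\le D(w)\le\rho,\qquad D(aw)\le K\kappa^{|a|}\rho,\qquad D(wc)\le K\kappa^{|c|}\rho .
\]

\begin{proposition}\label{prop:crit}
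Suppose that there are $K,\kappa,C_0$ and $\eps>0$ with the following property. For all small $\rho$, all $n\ge C_0|\log\rho|$ and all $x$ outside a set of measure $e^{-\eps n}$, at least $n/4$ positions of $x_0\dots x_n$ are left ends of $\rho$-active subwords. Then the suspension flow mixes exponentially.
\end{proposition}

\begin{proof}
We may assume that $\tau$ depends only on the future. Let $\cL h(x)=\sum_{\sigma y=x}J(y)h(y)$ be the transfer operator of $\nu$, with $\cL1=1$. Enlarge $\kappa$ so that $\tau$ and $\log J$ are Lipschitz for the usual metric $d_\kappa$. Put $\cL_zh=\cL(e^{z\tau}h)$ and $\|h\|_b=\|h\|_\infty+\operatorname{Lip}(h)/|b|$.

Fix a large integer $L$, then a small $\eta>0$, and put $\ell=10L$. Let $|b|$ be large and $\rho=1/|b|$, so that active words are longer than $\ell$. Take a multiple $n\asymp\log|b|$ of $\ell$ with $n\ge C_0\log|b|$ and $|b|\kappa^n\le\kappa^L$. We shall prove that
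\begin{equation}\label{eq:L1}
\|\cL_{ib}^{2n}h\|_{L^1(\nu)}\le e^{-cn}\qquad\text{whenever }\|h\|_b\le1 .
\end{equation}
Note that if $w$ is active and $aw$ is contained in an active word, then $\kappa^{|a|}\ge K^{-2}$. In particular, only $O(1)$ active subwords of a sequence can share a right end.

\step{Majorants}
Call $w$ \emph{usable} if $a_0w$ is active for some word $a_0$ with $|a_0|\le9L$, and no shorter prefix of $w$ has this property. Fix one such $a_0$ for each usable $w$. The cylinders $[w]$ are disjoint. Let $h_j=\cL_{ib}^{n+j\ell}h$. We construct functions $H_j\ge|h_j|$ by
\[
H_j=1\quad(j\le0),\qquad H_{j+1}=\cL^\ell(\chi_jH_j)\quad (j\ge0).
\]
Here $\chi_j=1-\eta$ on one cylinder $[A_wwc_w]$ for each usable $w$, and $\chi_j=1$ elsewhere. The word $A_w$ has length $\ell$ and ends with $a_0$, the word $c_w$ has length $L$, and both depend on $j$.

Suppose that $H_j$ has been constructed. For a past $a$ let $\omega_a(y,y')$ be the limit of $S_k\tau(a^ky)-S_k\tau(a^ky')$, where $a^k$ consists of the last $k$ letters of $a$. Let $w$ be usable and let $A$ be a word of length $\ell$ ending with $a_0$. We claim that for $y,y'\in[Aw]$ and any past $a$,
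\begin{equation}\label{eq:reg}
H_j(y')\le2H_j(y),\qquad |h_j(y)-e^{ib\omega_a(y,y')}h_j(y')|\le C\kappa^LH_j(y),
\end{equation}
with $C$ independent of $L$.

Along a common preimage branch, a factor $\chi_i$ with $i<j$ can distinguish $y$ from $y'$ only through an active word which starts before $A$ and ends in or after the last $L$ letters of $Aw$. Such a word cannot contain $Aw$, since $L$ is large. So there are $O(L)$ such factors, and the first inequality holds for small $\eta$.

For the second, undo the iterations one block of length $\ell$ at a time. At the $(k+1)$-th block, the weights at the two points have ratio $1+O(\kappa^{k\ell+L})$. Changing the past used in $\omega$ changes the phase by $O(\kappa^{k\ell+L})$, because $a_0w$ is active. The total error is therefore at most
\[
C\sum_{k\ge0}\kappa^{k\ell+L}\,\cL^{(k+1)\ell}H_{j-k-1}(y')+C|b|\kappa^{n+j\ell}.
\]
Since $\cL^{k\ell}H_{j-k}\le(1-\eta)^{-k}H_j$, this proves~\eqref{eq:reg}.

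\step{Cancellation}
Choose $a,a',c,c'$ with $|\Delta_{a_0w}(a,a';c,c')|\ge\rho/2K$. Let $A$ and $A'$ be the last $\ell$ letters of $aa_0$ and $a'a_0$. They differ, because $K\kappa^L<1/2K$. For $x\in[w]$ put $Z(x)=e^{ibS_\ell\tau(Ax)}h_j(Ax)$, and define $Z'$ in the same way from $A'$.

If $|Z(x)|\le\frac14H_j(Ax)$ for one $x$, then~\eqref{eq:reg} gives $|Z(x)|\le\frac34H_j(Ax)$ on all of $[w]$. We then take $A_w=A$ and any $c_w$. The same applies to $Z'$.

Otherwise, by~\eqref{eq:reg}, the increments of $\arg(Z/Z')$ on $[w]$ are given by $b\Delta_{a_0w}(a,a';\cdot,\cdot)+O(\kappa^L)$. Between $wc$ and $wc'$ the increment has modulus in $[1/3K,2]$. It is $O(\kappa^L)$ within each of the two cylinders obtained by keeping $L$ letters of $c$ or of $c'$. So on one of these cylinders, $[wc_w]$, the argument stays at distance $1/7K$ or more from $2\pi\bZ$. There, adding the two branches gains a fixed fraction of the smaller of their contributions to $\cL^\ell H_j$. These contributions are constant on $[w]$ up to a bounded factor. We let $A_w\in\{A,A'\}$ be the branch with the smaller one at some point of $[w]$. For small $\eta$ we obtain $|h_{j+1}|\le H_{j+1}$.

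\step{Counting}
With $m=n/\ell$ we have $\int H_m\,d\nu=\int\prod_{j<m}\chi_j\circ\sigma^{j\ell}\,d\nu$. At most $n/10$ positions lie among the first $L$ of a block. So, outside the exceptional set, there are at least $m/10$ values of $j$ for which $\sigma^{(j+1)\ell}x$ begins with a usable word $w$.

Read $x$ from right to left. At each such $j$ the preceding block is $A_w$ with conditional probability at least $c$. By the exponential Chebyshev inequality this happens at least $c'm$ times, outside a set of exponentially small measure. Now read $x$ from left to right. Each of these events is recognised at the right end of an active subword, so we can select successively $c''m$ such right ends which are $L$ apart. After each of them the next $L$ letters form $c_w$ with conditional probability at least $c$. Hence a fixed proportion of the factors $\chi_j$ equal $1-\eta$, again outside an exponentially small set. This proves~\eqref{eq:L1}.

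\step{Conclusion}
The remaining steps are standard. The Lasota--Yorke inequality and the spectral gap of $\cL$ turn~\eqref{eq:L1} into $\|\cL_{ib}^m\|_b\le|b|^{-c}$ for $m\ge C\log|b|$. Also $\|\cL_z^m\|_b\le Ce^{Cm}$ for $|z-ib|\le1$. The two-constants theorem, with $m\asymp\log|b|$, extends the first bound to a strip around the imaginary axis, with a smaller $c$. Iterating,
\[
\|\cL_z^m\|_{\operatorname{Lip}}\le|z|^C\kappa^m\qquad\text{for all }m,\quad|\Re z|\le c,\quad|\Im z|\ge C .
\]
This excludes eigenfrequencies of the flow, since they form a group, and it implies exponential mixing for H\"older observables~\cite{Po,Do98}.
\end{proof}

\section{Basic sets with one unstable direction}\label{sec:three}

Here we prove Theorem~\ref{thm:B}. Let $\Lambda$ be a non-trivial basic set of a $\cC^{2+\alpha}$ field, with $\dim E^u=1$. We treat two situations together: either $\alpha=0$, or $0<\alpha\le1$ and $\dim E^s=1$.

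Take a Markov family~\cite{Bo73}, and pass to a mixing component of a power of the shift and to a higher block presentation. The flow on $\Lambda$ is then a H\"older factor of a suspension as in Section~\ref{sec:crit}, and every Gibbs measure comes from a Gibbs measure $\nu$ on $\Sigma$~\cite{BR}. Each symbol has a smooth section with coordinates $(s,u)$, $u\in[-1,1]$. For $x\in\Sigma$, the Poincar\'e map $(f^s_k,f^u_k)$ from the section $x_k$ to the section $x_{k+1}$ strongly contracts $s$ and expands $u$. Call its transit time $\tau_k$.

The orbit coded by $x$ meets the $k$-th section at a point with first coordinate $s_k$. Its weak stable manifold meets the section in a graph $u=U_k(s)$. Put
\[
\phi_k(s)=f^s_k(s,U_k(s)),\qquad\phi_{k,n}=\phi_{n-1}\circ\dots\circ\phi_k .
\]
The strong stable manifolds are described by functions $T_k$, unique up to constants, with $T_k(s)=\tau_k(s,U_k(s))+T_{k+1}(\phi_k(s))$. The functions $U_k$, and $T_k$ modulo constants, are bounded in $\cC^{2+\alpha}$.

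Let $x=awc$ with $w=x_0\dots x_n$, and mark with a hat the objects attached to $aw\hat c$. Let $1/m_k(s)$ and $h_k(s)$ be the means over $u$ between $U_k(s)$ and $\hat U_k(s)$ of
\[
\partial_u(f_k^u-\hat U_{k+1}\circ f_k^s)\qquad\text{and}\qquad\partial_u(\tau_k+\hat T_{k+1}\circ f_k^s).
\]
Then $\log|m_k|$ and $h_k$ are bounded in $\cC^{1+\alpha}$. Subtracting the invariance equations shows that $p_k=\hat U_k-U_k$ and $q_k=\hat T_k-T_k$ satisfy, for $k<n$,
\begin{equation}\label{eq:pq}
p_k=m_k\cdot p_{k+1}\circ\phi_k,\qquad q_k=q_{k+1}\circ\phi_k+e_k,\qquad e_k:=h_kp_k .
\end{equation}
Put $e_n=q_n$, normalised to be bounded, and $\pi_{k,n}=\prod_{l=k}^{n-1}m_l\circ\phi_{k,l}$. A superscript $0$ refers to the case $\hat c=c$.

Let $\delta^s_{i,j}$ and $\delta^u_{i,j}$ be the suprema of $\|D\phi_{i,j}\|$ and $|\pi^0_{i,j}|$ over all sequences with the letters $x_i\dots x_j$. We write $\delta^{s}_w$ and $\delta^u_w$ when $(i,j)=(0,n)$. Both are submultiplicative and exponentially small in $j-i$. By bounded distortion, $\delta^u$ is multiplicative up to a bounded factor, so is $\delta^s$ when $\alpha>0$, and
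\[
\|e_k\|_{\cC^{1+\alpha}}\le C\delta^u_{k,n}.
\]
Iterating~\eqref{eq:pq} into the past gives
\begin{equation}\label{eq:Q}
\Delta_w(a,a';\hat c,c)=Q(a)-Q(a'),\qquad Q(a):=\sum_{k\le n}e_k(s_k(a)),
\end{equation}
where the functions $e_k$ with $k\ge0$ do not depend on the past. In particular
\begin{equation}\label{eq:upper}
D(x_i\dots x_j)\le C\sum_{k=i}^j\delta^s_{i,k}\delta^u_{k,j}.
\end{equation}
When $\alpha>0$ put $\xi(a')=(s_n(a')-s_n)/\phi_{0,n}'(s_0)$, so that $|\xi(a')|\asymp|s_0(a')-s_0|$. Taylor's formula and bounded distortion give, for $0\le k\le n$,
\begin{equation}\label{eq:taylor}
e_k(s_k(a'))-e_k(s_k)=\phi_{0,k}'(s_0)e_k'(s_k)\,\xi(a')+O\big(\delta^u_{k,n}(\delta^s_{0,k})^{1+\alpha}\big).
\end{equation}
We call $w$ \emph{$\alpha$-good}, with constants $K$ and $\kappa$, if $(\delta^s_{0,k})^{1+\alpha}\le K\kappa^k\delta^u_{0,k}$ for $0\le k\le n$.

We now define the generic condition. If $\alpha=0$, take two pasts $a_1=a$ and $a_2$, with weights $\omega=(1,-1)$. If $\alpha>0$, take three pasts $a_1=a$, $a_2$, $a_3$, with $\omega_1=\xi(a_2)-\xi(a_3)$ and cyclically. Since $\Lambda$ is non-trivial, we can always choose $c,\hat c$ so that $|p_n|$ is bounded below. For such a choice put
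\[
\Theta_k=\frac1{p_0(s_0(a_1))}\sum_i\omega_i\,e_k(s_k(a_i)).
\]
The weights annihilate constants, and also $\xi$ when $\alpha>0$. Hence
\begin{equation}\label{eq:dom}
|\Theta_k|\le C_K\kappa^{|k|}\qquad\text{if $w$ is $\alpha$-good.}
\end{equation}

Let $\mathsf p$ be the word of a periodic orbit with $\chi^u<(1+\alpha)\chi^s$. Its powers are uniformly $\alpha$-good. Fix the pasts $a_i$ and let $w$ begin with $\mathsf p^j$. As $j\to\infty$, each $\Theta_k$ converges, uniformly in the rest of $w$ and in $c,\hat c$, to
\[
\Theta_k^\infty=\sum_i\omega_i\,\varpi_{k,i}\,h_k^0(s_k(a_i)),\qquad\varpi_{k,i}=\lim_{n\to\infty}\frac{\pi^0_{k,n}(s_k(a_i))}{\pi^0_{0,n}(s_0(a_1))}\ne0,
\]
computed with the future $\mathsf p^\infty$ and the limiting weights. Indeed $h_l\to h_l^0$ and $m_l\to m_l^0$ for each $l$, and the products defining $\xi$ and $\varpi_{k,i}$ have uniformly exponentially small tails. We say that $\Lambda$ is \emph{nondegenerate} if $\Theta:=\sum_{k\in\bZ}\Theta_k^\infty\ne0$ for some such $\mathsf p$ and $a_i$.

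\begin{lemma}\label{lem:generic}
Nondegeneracy is $\cC^{2+\alpha}$-open. For $r\ge2+\alpha$ it is $\cC^r$-dense among the fields for which $\Lambda$ has a periodic orbit with $\chi^u<(1+\alpha)\chi^s$.
\end{lemma}

\begin{proof}
The coding persists under perturbation. Each $\Theta_k^\infty$ varies continuously and~\eqref{eq:dom} is locally uniform, which gives openness.

For density, let the sequences $a_i\mathsf p^\infty$ code distinct homoclinic orbits, so that $\omega_1\ne0$. Multiply the field by a smooth function close to $1$, which equals $1$ on these orbits and outside a small neighbourhood of a short segment of the first one. The Poincar\'e maps do not change. We can arrange that the differential of just one $\tau_k$ changes at the first orbit, by a non-zero covector which vanishes on the stable graph. Then only $h_k^0(s_k(a_1))$ changes in the series, so $\Theta$ changes.
\end{proof}

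\begin{lemma}\label{lem:lower}
If $\Lambda$ is nondegenerate, then $D(w)\ge c_K\delta^u_w$ for every $\alpha$-good word $w$.
\end{lemma}

\begin{proof}
Let $w'=\mathsf p^ja_0w$, where $a_0$ is a connecting word of bounded length. It is $\alpha$-good with constants independent of $j$. By~\eqref{eq:dom} there is $j$, independent of $w$, such that $|\sum_k\Theta_k|\ge|\Theta|/2$ for $w'$. By~\eqref{eq:Q}, $D(w)\ge D(w')\ge c\,\delta^u_{w'}\ge c_K\delta^u_w$.
\end{proof}

\begin{lemma}\label{lem:times}
Let $g_{i,j}=g(x_i\dots x_j)=O(j-i+1)$ be subadditive up to a constant, with $\lim\frac1n\int g_{0,n}\,d\nu<0$. For each $\eta>0$ there is $K$ with the following property. Outside a set of measure exponentially small in $n$, all but $\eta n$ of the $i\in[0,n]$ satisfy $g_{i,j}\le\log K$ for all $j\in[i,n]$.
\end{lemma}

\begin{proof}
There is $c>0$ such that $Y=\{g_{0,m}>-cm\}$ has measure below $\eta^2/2$ for large $m$. By large deviations for Gibbs measures, outside an exponentially small set there are at most $\eta^2n$ visits to $Y$ in $[0,n]$. By the maximal inequality, for all but $\eta n$ values of $i$ the frequency of visits is at most $\eta$ on every $[i,j]\subset[0,n]$. For these $i$ and small $\eta$,
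\[
g_{i,j}\le\frac1m\sum_{i\le k<j}g_{k,k+m}+Cm\le Cm.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:mix}
Let $\Lambda$ be nondegenerate. Then every Gibbs measure with $\chi^s>\chi^u$ mixes exponentially. If $\alpha>0$ and $\Lambda$ is also nondegenerate for the reversed flow, then every Gibbs measure mixes exponentially.
\end{proposition}

\begin{proof}
Let $\chi^s>\chi^u$. Apply Lemma~\ref{lem:times} to $\log(\delta^s_{i,j}/\delta^u_{i,j})+\eps(j-i)$ with small $\eps$. For most $i\le n/2$, all words $x_i\dots x_j$ with $j\le n$ are $0$-good. For a $0$-good word, \eqref{eq:upper} and Lemma~\ref{lem:lower} give
\[
D(w)\ge c_K\delta^u_w,\qquad D(awc)\le C_K\kappa^{|a|+|c|}\delta^u_w .
\]
The first $j$ with $C_K\delta^u_{i,j}\le\rho$ therefore gives a $\rho$-active word of length $O(|\log\rho|)$, and Proposition~\ref{prop:crit} applies.

For the second assertion, time reversal leaves only the case $\chi^s=\chi^u$. Fix a small $\eps>0$. Say that the left end of $w=x_0\dots x_n$ is \emph{balanced} if
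\[
|\log(\delta^s_{0,k}/\delta^u_{0,k})|\le\log K+\eps k\qquad(0\le k\le n),
\]
and define a balanced right end symmetrically. Suppose that both ends are balanced. Then $w$ is $\alpha$-good for both directions of time. Put $\beta=q_0'(s_0)$. Summing~\eqref{eq:taylor}, and the corresponding estimate for derivatives, gives
\[
Q(a')-Q(a)=\beta\,\xi(a')+O_K(\delta^u_w),\qquad\|q_0'\|_\infty\le C|\beta|+O_K(\delta^u_w).
\]
Since $\sup|\xi|\asymp1$, the first estimate and Lemma~\ref{lem:lower} show that
\begin{equation}\label{eq:beta}
D(w)\asymp_K\delta^u_w+\sup_{\hat c}|\beta| .
\end{equation}
The second estimate and~\eqref{eq:Q} then give $D(aw)\le C_K\kappa^{|a|}D(w)$ for finite words $a$. Reversing time, $D(wc)\le C_K\kappa^{|c|}D(w)$ and $D(w)\ge c_K\delta^s_w$.

It remains to find many such words with $D(w)\asymp\rho$. Along $x$ define
\begin{align*}
g_k&=(h_k^0)'(s_k)+h_k^0(s_k)\sum_{l\ge k}\phi_{k,l}'(s_k)\,(\log|m_l^0|)'(s_l)=O(1),\\
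B_{i,j}&=\sum_{i\le k<j}\phi'_{i,k}(s_i)\,g_k\,\pi^0_{k,j}(s_k),\qquad Z_{i,j}=|B_{i,j}|+\delta^s_{i,j}+\delta^u_{i,j}.
\end{align*}
Since $\alpha>0$, interpolation shows that $(h_k,m_k)$ is within $C\kappa_0^{n-k}$ of $(h_k^0,m_k^0)$ in $\cC^1$, where $\kappa_0<1$ does not depend on $\eps$. Differentiating $e_k=h_k\pi_{k,n}\cdot p_n\circ\phi_{k,n}$, and enlarging $\kappa_0$ if necessary, we get
\[
\beta=B_{0,n}\,p_n(s_n)\prod_{l<n}\frac{m_l(s_l)}{m^0_l(s_l)}+O\Big(\sum_{k=0}^n\delta^s_{0,k}\delta^u_{k,n}\kappa_0^{n-k}\Big).
\]
The product is comparable to $1$, and so is $\sup_{\hat c}|p_n(s_n)|$. The error is $O_K(\delta^s_w)$, because the right end is balanced. With~\eqref{eq:beta} this gives $D(w)\asymp_KZ_{0,n}$.

From its definition, $Z$ satisfies
\[
Z_{i,j}\le C\kappa^{j-i},\qquad Z_{i,j+1}\ge cZ_{i,j},\qquad Z_{i,j}\le C\kappa^{i'-i}Z_{i',j}\quad(i\le i'\le j),
\]
with constants independent of $K$. Let $j(i)$ be the first $j$ with $Z_{i,j}\le\rho$. Then $Z_{i,j(i)}\asymp\rho$, we have $j(i)-i=O(|\log\rho|)$, and $i\mapsto j(i)$ is at most $C$-to-one. Apply Lemma~\ref{lem:times} to $\pm\log(\delta^s_{i,j}/\delta^u_{i,j})-\eps(j-i)$, in both directions of time. Outside an exponentially small set, all but $C\eta n$ of the words $x_i\dots x_{j(i)}$ with $0\le i\le n/2$ have both ends balanced. After multiplying $\rho$ by a constant these words are active, and Proposition~\ref{prop:crit} applies.
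\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The finitely many basic sets persist under perturbation, so we may work locally with one of them.

For (1), require that either $\Lambda$ is nondegenerate or all its invariant measures have $\chi^s<\chi^u$, and require the same of the reversed flow. The second alternative is open. When it fails, density of periodic measures gives a periodic orbit with $\chi^u<(1+\alpha)\chi^s$. By Lemma~\ref{lem:generic} our requirement is $\cC^{2+\alpha}$-open and $\cC^r$-dense. Proposition~\ref{prop:mix}, applied to the flow or to its reverse, covers every Gibbs measure.

For (2) take $\alpha=0$, and let $\cO$ be the open set of fields for which $\Lambda$ has a periodic orbit with $\chi^s>\chi^u$. Outside $\cO$ no Gibbs measure has $\chi^s>\chi^u$, by density of periodic measures and upper semicontinuity of $-\chi^s$. The required set consists of the nondegenerate fields together with the complement of $\overline\cO$.
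\end{proof}

\section{Attractors with flat homoclinic orbits}\label{sec:flat}

We turn to Theorem~\ref{thm:C}. From now on $r\ge2$ is an integer and $L=100r$. Let $\cN=\mathbb D\times\mathbb T$ be the solid torus, with coordinates $(s_1,s_2,u)$. We work with pairs $(f,\tau)$, where $f$ embeds $\cN$ into its interior and $\tau>0$, and we put
\[
\tilde f(z,t)=(f(z),t+\tau(z)).
\]
Vector fields reappear only at the end of Section~\ref{sec:slow}.

\subsection*{Jets}
Consider $r$-jets of surfaces $y=\psi(x,u)$, $t=\theta(x,u)$ through the origin of $\bR^4$, with $D\psi(0)=0$. Let $\psi_{ac}$ ($2\le a+c\le r$) and $\theta_{ac}$ ($1\le a+c\le r$) be the coefficients of $x^au^c$. The map $\diag(e^{-\lambda},e^{-m\lambda},e^{l\lambda},1)$ of $(x,y,u,t)$ multiplies them by
\[
e^{(a-cl-m)\lambda}\qquad\text{and}\qquad e^{(a-cl)\lambda}.
\]
Move $(m,l)$ along the segments from $(L^2,L)$ to $(L^2,\frac1{2r})$ and on to $(\frac14,\frac1{2r})$. No exponent decreases along this path. Those with $a=0$ stay negative, and those of $\theta_{a0}$ stay positive.

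Each remaining coefficient is called \emph{critical}. Its exponent passes from negative to positive at a single point: at $l=a/c$ for $\theta_{ac}$, and at $m=a-c/2r$ for $\psi_{ac}$. None does so at $m=1$. Two critical coefficients share this point only if they are coefficients of $\theta$ with proportional $(a,c)$.

Finally, $\diag(e^{-L^2\lambda},e^{-\lambda},e^{L\lambda},1)$ expands the coefficients with $a\ge1$ and contracts the others. These are the same signs as at the end of the path.

\subsection*{The model}
We introduce \emph{special letters}, each with a linear map of $(s_1,s_2,u)$.
\begin{itemize}
\item The letter $0$ has $\diag(e^{-\lambda},e^{-L^2\lambda},e^{L\lambda})$.
\item The letter $*$ has $e^{-\lambda}R_{\pi/2}\oplus e^{\lambda/2r}$, where $R_\vartheta$ rotates $s$ by $\vartheta$.
\item For each critical $\zeta$, the letters $E_\zeta$ and $C_\zeta$ have respectively $\frac12$ and $2$ times $\diag(e^{-\lambda},e^{-m\lambda},e^{l\lambda})$. Here $(m,l)$ is the point where the exponent of $\zeta$ vanishes, and the first two entries are exchanged if $m<1$.
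\end{itemize}
For each special letter other than $*$, the first axis is thus the weak stable one.

Let $D$ be the number of special letters plus two, and let $\lambda$ be large. Take a smooth expanding circle map $g$ of degree $D$ fixing $0$. Label its $D$ Markov intervals by letters, the first and last being non-special. We ask that the interval of each special letter contain an arc which is mapped affinely, with the prescribed slope, onto $[\frac14,\frac34]$. Let $h$ be a smooth monotone map of degree one which is constant on $[\frac14,\frac34]$. Using lifts, put
\[
f_*(s,u)=\big(A(u)s+\tfrac12e^{2\pi i\,h(g(u))/D},\ g(u)\big),\qquad\tau_*=1 .
\]
Here $\det A>0$, $\|A\|\le e^{-\lambda/4}$, and $A$ is the prescribed matrix on each special arc. This is a solenoid map, and it is affine over the special arcs. The image of the core is an unknotted closed braid. Adding full twists to $A$ over a non-special interval, we make $f_*$ isotopic in $\bR^3$ to the inclusion of $\cN$.

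We consider words $\fh$ made of runs of the letters $E_{\zeta_1},C_{\zeta_1},E_{\zeta_2},C_{\zeta_2},\dots$, where the critical coefficients are listed in the order of the path. A run of $*$ is inserted where the path crosses $m=1$. The runs of $E_\zeta$ and $C_\zeta$ form the \emph{stage} of $\zeta$.

As all runs become long, the first and last points of the stage of $\zeta$, on the orbit $0^\infty\fh0^\infty$, converge to two isolated points of a heteroclinic chain. Near each of them use centred coordinates, with $(x,y)=(s_1,s_2)$ before the run of $*$ and $(x,y)=(s_2,s_1)$ after it. Precompose $\tilde f_*$ with the shear which adds $\pm\eps x^au^c$ to $y$ (if $\zeta=\psi_{ac}$) or to $t$ (if $\zeta=\theta_{ac}$). We use opposite signs at the two points, and cut the shears off away from the rest of the chain. For a small $\eps>0$ this defines $(f_0,\tau_0)$. The shears have degree at least two, so they preserve the chain and the derivatives along it.

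Let $\cV$ be the $\cC^r$ ball of radius $\eta\ll\eps$ around $(f_0,\tau_0)$. For $(f,\tau)\in\cV$, the attractor of $f$ is coded by a map $\pi_f$ defined on the full shift $\Sigma$ on $D$ letters. Let $P=\pi_f(0^\infty)$. The fixed points of the other special letters are called \emph{auxiliary}.

\begin{lemma}\label{lem:flat}
Let $(f,\tau)\in\cV$ be $\cC^\infty$. For each large $n$ there are a $\cC^\infty$ map $f_n$ and a word $\fh$ of length $O(n)$ such that:
\begin{enumerate}
\item $f_n\to f$ in $\cC^{r+1}$, and $f_n=f$ outside the $2n^{-1/2r}$-neighbourhoods of the auxiliary fixed points;
\item along the orbit $0^\infty\fh0^\infty$ of $f_n$ there is an $\tilde f_n$-invariant sequence $\fj_k$ of $r$-jets of surfaces, which is bounded, uniformly in $n$, at the times outside $\fh$;
\item the tangent plane of $\fj_k$ projects to the sum of $E^u$ and a line in $E^s$. This line tends to the weak stable direction of $P$ as $k\to-\infty$, and to the strong one as $k\to+\infty$.
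\end{enumerate}
\end{lemma}

\begin{proof}
Take parameters $\xi_*,\xi_\zeta\in[-10,10]$. Near the fixed point of $E_\zeta$, precompose $f$ with the homothety of ratio $e^{\xi_\zeta/n}$. Near that of $*$, precompose it with the rotation of $s$ by $\xi_*/n$. Cut these off between the radii $n^{-1/2r}$ and $2n^{-1/2r}$, so that (1) holds. The runs of $E_\zeta$ and $*$ have length $n$, and that of $C_\zeta$ has a length $n_\zeta\asymp n$ chosen below. Implied constants depend only on the model, and $n$ is so large that errors $o(1)$ are absorbed in $O(\eta)$.

\step{Frames}
We choose frames $(e_x,e_y,e_u)$ along the orbit, with $e_u\in E^u$ and $e_x,e_y\in E^s$. Before the run of $*$, let $e_x$ follow the invariant line which stays near the first axis. Let $e_y$ follow the invariant line which projects to the second axis at the start of that run. Transport both through the run.

The stable derivative at the fixed point of $*$ is conjugate to a similarity by a matrix $O(\eta)$-close to the identity. The orbit approaches this point exponentially, and $f$ is $O(\eta)$-close in $\cC^2$ to an affine map there. So the product along the run is a similarity up to a relative error $O(\eta)$. Its angle is $\xi_*+O(\eta)$ plus a number independent of the parameters.

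At the end of the run there is a unique line in $E^s$ whose forward iterates stay near the second axis. Let $O_*$ be a continuous determination, modulo $\pi$, of the angle from this line to $e_x$, chosen so that
\begin{equation}\label{eq:Ostar}
|O_*-\xi_*|\le2 .
\end{equation}
Rotate $e_x$ and $e_y$ back by $O_*$, and continue by invariance. For the moment we identify jets across this rotation by their coefficients. This is the true identification when $O_*=0$. The frames are nearly orthogonal, they are $O(\eta)$-close to the axes outside the run of $*$, and the derivative at each step is diagonal.

Give the three vectors at time $k$ a common length $\varrho_k$, equal to $1$ before $\fh$ and constant between stages and after $\fh$. During the stage of $\zeta$, choose $\varrho_{k+1}/\varrho_k$ so that the multiplier of $\zeta$ is exactly $1$. This ratio is $\frac12+O(\eta)$ on $E_\zeta$ and $2+O(\eta)$ on $C_\zeta$. Its deviations from the values at the fixed points sum to $O(\eta)$, by exponential convergence of the orbit and of the frames. So we can choose $n_\zeta$, independently of the parameters, such that the first and last times $k',k''$ of the stage satisfy
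\begin{equation}\label{eq:ratio}
|\log(\varrho_{k''}/\varrho_{k'})-\xi_\zeta|\le2 .
\end{equation}
Then $\varrho_k\asymp1$ at the ends of the stages, and $\sum\varrho_k=O(1)$ over the stages.

\step{The recursion}
Order the coefficients by degree, with $\psi$ before $\theta$ in each degree. In our frames, the invariance of $(\fj_k)$ reads
\[
\zeta_{k+1}=\gamma^\zeta_k\,(\zeta_k+b_k^\zeta)
\]
for each coefficient $\zeta$. Here $b_k^\zeta$ is a polynomial in the earlier coefficients, with coefficients $O(\eta\varrho_k)$. If $\zeta$ is critical, the shears add $\pm\eps\varrho_k^{\,j}$ to it at $k'$ and $k''$, with opposite signs, where $j=a+c-1$ for $\psi_{ac}$ and $j=a+c$ for $\theta_{ac}$.

If $\zeta$ is not critical, then $|\gamma_k^\zeta|$ is always at most $\frac12$ or always at least $2$, and we take the unique bounded solution. If $\zeta$ is critical, then $\gamma_k^\zeta=1$ on its stage and on the adjacent stages with the same $(m,l)$. Its modulus is at most $\frac12$ before this interval and at least $2$ after it. We use the solution bounded at $-\infty$ up to the end of the interval, and the solution bounded at $+\infty$ afterwards. Let $O_\zeta$ be the jump between them.

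By induction all coefficients are $O(1)$ and continuous in the parameters. The jump is a weighted sum of the $b^\zeta_k$, with weights equal to $1$ on the interval and decaying geometrically outside it. Hence
\[
O_\zeta=\pm\eps\,(\varrho_{k'}^{\,j}-\varrho_{k''}^{\,j})+O(\eta).
\]
By \eqref{eq:Ostar}, \eqref{eq:ratio} and $\eta\ll\eps$, each of the functions $O_*$, $O_\zeta$ has opposite signs on the two faces of the cube where its own parameter is $\pm10$. The Poincar\'e--Miranda theorem gives a common zero, for which (2) and (3) hold.
\end{proof}

\section{Smooth horseshoes with small escape rate}\label{sec:horse}

In this section we choose the measure and find the horseshoes. Let $\Upsilon\ge0$ be a smooth function on $\cN$ which vanishes only at the point $P$ of $f_0$ and equals $1$ at its auxiliary fixed points. Let $\nu=\nu_\beta$ be the equilibrium state of $-\beta\,\Upsilon\circ\pi_{f_0}$ on $\Sigma$. The attractors are bi-H\"older conjugate, so for $(f,\tau)\in\cV$ the suspension of $(\pi_f)_*\nu$ is a Gibbs measure of the flow~\cite{BR}. The pressure is non-negative. Hence $\nu_\beta$ tends to the point mass at $0^\infty$ as $\beta\to\infty$, and the Gibbs property gives
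\begin{equation}\label{eq:gibbs}
\nu[ww']\ge C_\beta^{-1}\nu[w]\,\nu[w'],\qquad\nu[\mathsf a^k]\le C_\beta e^{-\beta k}\quad\text{for special letters }\mathsf a\ne0 .
\end{equation}

The stable discs of $f$ are graphs over $\mathbb D$. Let $A_f(\omega)$ be the derivative of $f$ along the disc at $\pi_f(\omega)$, read in the coordinate $s$, and let $A_f^n$ be the corresponding cocycle. The matrices $A_f^{\pm1}$ are bounded and H\"older in $\omega$, uniformly on $\cV$. Put
\[
\chi_n(f)=\frac1n\int\log\|A_f^n\|\,d\nu,\qquad\chi(f)=\inf_n\chi_n(f)=\lim_n\chi_n(f).
\]
A \emph{split pair} consists of two sequences which agree at all $k\ge0$ and differ at $-1$. If $d_n$ is the difference of their $s$-coordinates at time $n$, then $d_n=B_nd_0$. Here $B_n$ is the product of the means of the stable derivative over the segments joining the two orbits.

\begin{lemma}\label{lem:rot}
Let $(f,\tau)\in\cV$ be $\cC^\infty$ and put $f^\vartheta=R_\vartheta\circ f$ for $|\vartheta|\le\eta$. There are $C$ and $\eps_1>0$, depending only on the model, such that:
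\begin{enumerate}
\item for every interval $I$ and every $n$,
\[
\frac1{|I|}\int_I\chi(f^\vartheta)\,d\vartheta\ge\frac1{|I|}\int_I\chi_n(f^\vartheta)\,d\vartheta-\frac1n\log\frac{Cn}{|I|};
\]
\item for almost every $\vartheta$, every split pair whose non-zero letters have upper density at most $2\eps_1$ satisfies $|d_n|\ge e^{-n}\|B_n\||d_0|$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $R_\vartheta\circ f_*$ the stable discs are horizontal and independent of $\vartheta$. Differentiating the invariance equation twice shows that those of $f^\vartheta$ are graphs of functions of $(s,\vartheta)$ whose first and second derivatives are $O(\eps+\eta)$. Hence each factor $\bar A$ of $A^n$ or of $B_n$ satisfies
\[
\partial_\vartheta\bar A\cdot\bar A^{-1}=R_{\pi/2}+O(\eps+\eta),\qquad\det\bar A>0 .
\]
Let $B$ be a product of $n$ such factors and $e$ a fixed vector. As $\vartheta$ increases, $Be$ turns forward with speed at least $\frac12$, and $B^{-1}e$ turns backward. Both turn through a total angle $O(n)$. The vector $d_0$ also turns forward with speed at least $\frac12$, since $R_{-\vartheta}d_0$ has length bounded below and small derivative.

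Let $v(\vartheta)$ be $d_0$ or $A^ne$. Then
\begin{equation}\label{eq:weg}
\operatorname{Leb}\{\vartheta:|Bv|\le\rho\|B\||v|\}\le Cn\rho .
\end{equation}
Indeed, the inequality forces $v$ to make an angle $O(\rho)$ with the line of $B^{-1}e_1$ or of $B^{-1}e_2$. These angles increase with speed at least $\frac12$, by $O(n)$ in total.

Apply~\eqref{eq:weg} with $B=A^n(\sigma^n\omega)$ and $v=A^n(\omega)e_i$, $i=1,2$. It shows that the mean over $I$ of $\log(\|A^n\circ\sigma^n\|\|A^n\|/\|A^{2n}\|)$ is at most $\log(Cn/|I|)$. Integrating in $\omega$ and summing over $n,2n,4n,\dots$ gives (1).

The ratio $|d_n|/\|B_n\||d_0|$ is determined, up to an error $e^{-n}$, by the letters in $[-C_1n,C_1n]$, where $C_1$ depends only on the model. For small $\eps_1$, at most $e^{n/2}$ pairs of such words have a proportion at most $3\eps_1$ of non-zero letters. Now (2) follows from~\eqref{eq:weg} with $\rho=2e^{-n}$ and the Borel--Cantelli lemma.
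\end{proof}

\begin{lemma}\label{lem:horse}
There is $\delta>0$ such that the following holds for small $\eta$ and large $\beta$. Suppose that $\chi(f)>-\lambda-\delta$ and that $f$ has the property in Lemma~\ref{lem:rot}(2). Then for every large $N$ there is a set $W\ni0^N$ of words of length $N$, with $\sum_{w\in W}\nu[w]\ge\frac12$, whose concatenations code a compact invariant set $K$ with these properties. It avoids the auxiliary fixed points, each strong stable manifold meets it at most once, and over it $E^s=E^{ws}\oplus E^{ss}$ with
\begin{equation}\label{eq:rates}
\begin{gathered}
\|Df^n|E^{ws}\|\ge ce^{-2\lambda n},\qquad\|Df^n|E^{ss}\|\le Ce^{-(L^2-2)\lambda n},\\
ce^{(L-1)\lambda n}\le\|Df^n|E^u\|\le Ce^{(L+1)\lambda n}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We choose in turn a small $\eps_1$ as in Lemma~\ref{lem:rot}, a large $k$, and a small $\delta$. The sum of the stable exponents is close to $-(1+L^2)\lambda$, so there is a top Oseledets line $e(\omega)$. Call $\omega$ \emph{regular} if $\omega_j=0$ for $|j|\le k$ and $e(\omega)$ is within the angle $\frac1{10}$ of the first axis.

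The first condition has probability close to $1$. Under it, $\log\|A|e\|\le-\lambda+O(\eta)$, with a definite loss if the second condition fails. Since $\int\log\|A|e\|\,d\nu>-\lambda-\delta$, regular points have measure at least $1-\eps_1/4$. By the maximal ergodic theorem, with probability at least $\frac12$ the irregular times have frequency at most $\eps_1$ in every initial and every final segment of $[0,N]$. Let $W$ consist of $0^N$ and the words $\omega_0\dots\omega_{N-1}$ of these $\omega$.

Let $\omega'$ be a concatenation which contains the word of $\omega$ at $[0,N)$. The two sequences agree on $[-k,N+k]$, so their matrices at time $j$ differ by at most $\epsilon_j=C\kappa^{k+\min(j,N-j)}$. Iterate along $\omega'$ a line within $\frac15$ of the first axis, and let $\angle_j$ be its angle with $e(\sigma^j\omega)$. Always $\angle_{j+1}\le C\angle_j+C\epsilon_j$. At regular times with $\angle_j\le\frac3{10}$ we have $\angle_{j+1}\le\frac12\angle_j+C\epsilon_j$. There are at most $\eps_1(j-i+\min(i,N-i))$ irregular times in $[i,j)$. If $(2C)^{\eps_1}\le\min(\frac43,\kappa^{-1})$, induction therefore gives
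\[
\angle_j\le(\tfrac23)^j\angle_0+C\kappa^k .
\]
So each word maps the cone of angle $\frac15$ strictly into itself. Its vectors are multiplied by at least $\frac12e^{-\lambda}$ at each regular time. At these times the determinant and the unstable derivative are close to those of the letter $0$. For small $\eps_1$ this yields the splitting and~\eqref{eq:rates}.

Two distinct points of $K$ on one strong stable manifold would give, after a shift, a split pair as in Lemma~\ref{lem:rot}(2) with $|d_n|=O(e^{-(L^2-3)\lambda n})$. The factors of $B_n$ are asymptotic to those of $A^n$, so cone invariance gives $\|B_n\|\ge ce^{-3\lambda n}$. This is a contradiction.
\end{proof}

We now use two known results. By Bonatti and Crovisier~\cite[\S1.1]{BC}, if a compact invariant set of a $\cC^k$ diffeomorphism has a $k$-normally hyperbolic splitting $E^{ss}\oplus E^c$ and meets each strong stable manifold at most once, then it lies in the interior of a locally invariant $\cC^k$ submanifold tangent to $E^c$.

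The second is the section theorem~\cite[\S3]{HPS}, in the following local form. Let a $\cC^k$ bundle map cover a diffeomorphism $g$ near a compact invariant set. Suppose that over this set it preserves a continuous section, along which its $n$-th iterate contracts fibres by $C\gamma_1^n$, while $\|Dg^{-n}\|\le C\gamma_2^n$ with $\gamma_2\ge1$ and $\gamma_1\gamma_2^k<1$. Then the section has a locally invariant $\cC^k$ extension. (One uses adapted norms, and cuts the bundle map off to a fixed smooth section away from the set.)

By~\eqref{eq:rates} and $L=100r$, for a $\cC^\infty$ pair these results give, near $K$:
\begin{itemize}
\item a locally invariant $\cC^{r+3}$ surface $S\supset K$ tangent to $E^{ws}\oplus E^u$;
\item a $\cC^{r+2}$ line field $V^u$ on $S\times\bR$ extending the unstable direction of $\tilde f$;
\item a $\cC^{r+2}$ line field $V^s$ on $\cN\times\bR$ extending the strong stable direction of $\tilde f$.
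\end{itemize}
Both line fields are independent of $t$ and locally invariant under $\tilde f$.

\section{Dense failure of exponential mixing}\label{sec:slow}

We complete the proof of Theorem~\ref{thm:C} by an induction. Given $\beta$, call an open set $\cO\subset\cV$ \emph{rich} if it contains a $\cC^\infty$ pair $(f,\tau)$ such that $(f^\vartheta,\tau)\in\cO$ and $\chi(f^\vartheta)>-\lambda-\delta$ for a set of $\vartheta\in(-\eta,\eta)$ of positive measure.

\begin{proposition}\label{prop:step}
Let $\beta$ be large, depending only on the model. Let $\cO$ be rich and $j\ge1$. Then there are a rich set $\cO'$ of diameter less than $1/j$ with $\overline{\cO'}\subset\cO$, a time $T>0$ and a smooth function $\Phi$ supported in $\cN\times(0,\frac1{10})$ such that the suspension of every pair in $\cO'$ satisfies
\begin{equation}\label{eq:fail}
|\rho_{\Phi,\bar\Phi}(T)|>j\,e^{-T/j}\|\Phi\|^2_{\cC^1}.
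\end{equation}
\end{proposition}

\begin{proof}
Replacing $f$ by a suitable $f^\vartheta$, we may assume that Lemma~\ref{lem:horse} applies to $f$ and that $0$ is a Lebesgue point of $\vartheta\mapsto\chi(f^\vartheta)$. Fix $N$ so large that $\log(3C_\beta)<N/10j$ and $W'=W\setminus\{0^N\}$ has mass at least $\frac13$. This fixes $K$, $S$, $V^u$ and $V^s$. Apply Lemma~\ref{lem:flat} with $n$ large; this does not change $f$ near $K$. Implied constants may now depend on everything except $n$.

\step{Step 1: gluing two surfaces}
Fix a large $k_0$. Let $q^-$ and $q^+$ be the points of the homoclinic orbit $k_0$ steps before and after $\fh$, so that both are close to $P$.

At $q^-$, the jet $\fj_k$ lies in $S\times\bR$ to order $r$, and $V^u$ is tangent to it to order $r-1$. Indeed, both defects are bounded as $k\to-\infty$, and both are transported by the dynamics. At each backward step, a lowest order non-zero term of the first would be multiplied by at least $e^{(L^2-r-1)\lambda}$. Once the first vanishes, such a term of the second would be multiplied by at least $e^{(L-r)\lambda}$. Likewise $V^s$ is tangent to the jet at $q^+$ to order $r-1$, since this defect would grow by a factor at least $e^{(L^2-rL)\lambda}$ at each forward step.

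Saturating transversal curves, we realise these two jets by surfaces $S^\pm$ of fixed size and bounded $\cC^{r+1}$ norm. The surface $S^-\subset S\times\bR$ is a union of $V^u$-curves. It is the graph of a function $\theta$, which we extend smoothly off $S$. The surface $S^+$ is the union of the $V^s$-curves through a curve $\gamma$ tangent to the unstable cone.

Transport $S^-$ forward and $S^+$ backward to the middle of the run of $*$. After a translation in $t$ we obtain two graphs with the same $r$-jet, over a disc of radius $e^{-O(n)}$, with $\cC^{r+1}$ norms $e^{O(n)}$. Consider the shear which adds their difference to $(y,t)$, cut off at radius $e^{-Cn}$. For large $C$ its support contains no other point of the orbit, and it is $e^{O(n)-Cn}$-close to the identity in $\cC^r$. Precomposing $\tilde f_n$ with it gives a pair $(f',\tau')$, which tends to $(f,\tau)$ in $\cC^r$. For this pair, the passage along $\fh$ maps an $e^{-O(n)}$-neighbourhood of $q^-$ in $S^-$ into $S^+$.

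\step{Step 2: a subshift}
Let $v=0^\ell\fh0^\ell$. Here $\ell\asymp n$ is a multiple of $N$, so large that orbits following $v$ pass well inside the neighbourhood just mentioned. Fix $w_*\in W'$. For a large integer $J$, let $\cW$ be the set of words
\[
w_1\,0^{2N}\,w_2\,0^{3N}\cdots0^{JN}\,w_J,\qquad w_i\in w_*(W')^nw_* .
\]
Let $p$ be the common length of the words $vw$, $w\in\cW$, and let $\Omega$ be the subshift of their concatenations.

The runs of zeros between consecutive $w_i$ are recognisable by their lengths. Each window of length $m_0=3(|v|+(n+2)N)$ contains a complete one, which determines the position modulo $p$. So $\Omega$ is of finite type with memory $m_0$. We have $m_0=O(n)$ with a constant independent of $J$, while $p\ge JnN$. Using also~\eqref{eq:gibbs}, we can fix $J$ so that, for large $n$:
\begin{enumerate}
\item[(a)] the words of $\cW$ have length at least $p/2$;
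\item[(b)] for every $Q$, the cylinders of the concatenations of $Q$ words $vw$ have total measure at least $e^{-Qp/5j}$;
\item[(c)] if $\omega\in\Omega$ and $\pi_{f'}(\omega')$ is within $2e^{-\lambda p}$ of $\pi_{f'}(\omega)$, then $\omega'$ agrees with $\omega$ on $[-m_0,m_0]$.
\end{enumerate}
For (c), note that $\Omega$ stays a fixed distance from the boundaries of the Markov partition. We have $p\asymp n$.

We identify $\Omega$ with its image in $\cN$. Let $\Omega_0$ consist of its points which are $k_0$ steps before the word $\fh$. For $z\in\Omega_0$, let $w(z)\in\cW$ be the word just traversed, and put $F=(f')^p$.

\step{Step 3: the roof is almost cohomologous to a locally constant function}
We claim that there are numbers $T_w$ such that, for $z\in\Omega_0$,
\begin{equation}\label{eq:cohom}
S_p\tau'(z)=T_{w(Fz)}+\theta(Fz)-\theta(z)+O(\epsilon),\qquad\epsilon:=e^{-40r\lambda p}.
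\end{equation}
Let $\gamma_w$ be the arc of $\gamma$ whose points follow the word $0^{\ell-k_0}w0^{\ell-k_0}$ and arrive within a small fixed $u$-distance of $q^-$. Let $\Gamma_w\subset S^+$ be the union of the short $V^s$-arcs through it. The orbits of these points stay near $K$ during this word. By (a), \eqref{eq:rates} and local invariance, the following are $O(\epsilon)$ on arrival:
\begin{itemize}
\item the lengths of the $V^s$-arcs;
\item the distance from the image of $\gamma_w$ to $S\times\bR$;
\item the angle between this image and $V^u$.
\end{itemize}
The first two contract at the strong stable rate. The third contracts at the rate $e^{-(L-2)\lambda}$ or faster, up to errors bounded by a multiple of the second. The function $t-\theta$ is constant along $V^u$. So it equals a constant $T_w$, up to $O(\epsilon)$, on the image of $\Gamma_w$.

For $z\in\Omega_0$, take $z'\in S$ on the stable disc of $z$ at distance $O(\operatorname{dist}(z,S))$ from $z$. The point $(z',\theta(z'))\in S^-$ is carried into $S^+$. It lands in $\Gamma_{w(Fz)}$, since its $V^s$-arc shrinks and follows the orbit of $z$. Hence $Fz'$ is within $O(\epsilon)$ of $S$, and~\eqref{eq:cohom} holds with $z'$ in place of $z$. Stable discs are contracted, so
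\[
\operatorname{dist}(Fz,S)\le C\epsilon+\tfrac12\operatorname{dist}(z,S).
\]
Since $F(\Omega_0)=\Omega_0$, all of $\Omega_0$ is within $O(\epsilon)$ of $S$. Thus $|z-z'|=O(\epsilon)$, the Birkhoff sums of $z$ and $z'$ differ by $O(\epsilon)$, and~\eqref{eq:cohom} follows.

\step{Step 4: separation}
We claim that if $z,z'\in\Omega_0$ and $w(z)\ne w(z')$, then
\begin{equation}\label{eq:sep}
|z-z'|\ge e^{-4\lambda p}.
\end{equation}
By the local product structure we may assume, at the cost of a constant factor, that they have the same future. Just after their last different letter, the two orbits are within $o(1)$ of a split pair in $K$, because of the runs $0^\ell$.

A split pair in $K$ does not lie on one strong stable manifold, so the direction of its displacement tends to $E^{ws}$. By compactness, after a bounded time the displacement is short and well inside a thin invariant cone around $E^{ws}$. The same then holds for our orbits. They stay near $K$ until they reach $z$ and $z'$, so their displacement remains in the cone. Its final length is at least $ce^{-3\lambda p}$, which proves~\eqref{eq:sep}.

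\step{Step 5: changing the roof}
Put $b=e^{10r\lambda p}$, and choose $G_w\in[0,2\pi)$ with $bT_w+G_w\in2\pi\bZ$. By~\eqref{eq:sep} and (c) there is a smooth function $G$ with $\|G\|_{\cC^r}\le Ce^{5r\lambda p}$, which equals $G_{w(z)}$ within $e^{-5\lambda p}$ of each $z\in\Omega_0$ and vanishes within that distance of $\Omega\setminus\Omega_0$.

Take also a smooth $\Psi:\cN\to[0,1]$ with $\|\Psi\|_{\cC^r}\le Ce^{r\lambda p}$, which vanishes within $e^{-\lambda p}$ of $\Omega$ and equals $1$ beyond twice that distance. The roofs
\[
\tau_\xi=\tau'+G/b+\xi\,b^{-1/2}\Psi,\qquad|\xi|\le1,
\]
tend to $\tau$ in $\cC^r$.

Let $B\ge0$ be a bump function of radius $e^{-C_2p}$ around a fixed point of $F$ in $\Omega_0$, equal to $1$ on the ball of half that radius. Let $Q$ be a large fixed integer. Suppose that $z$ lies in the attractor, that $z$ and $(f')^kz$ lie in $\operatorname{supp}B$ with $0<k\le4Qp$, and that $S_k\Psi(z)<1$. By (c), the orbit segment follows a periodic sequence of $\Omega$ of period $k$. If $C_2$ is large, independently of $Q$, the segment is within $\epsilon$ of this periodic orbit. Therefore, by~\eqref{eq:cohom},
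\begin{equation}\label{eq:phase}
S_k\Psi(z)=0\qquad\text{and}\qquad bS_k\tau_\xi(z)\in2\pi\bZ+o(1).
\end{equation}

Let $\Phi(z,t)=B(z)\varphi(t)e^{ibt}$, where $\varphi\ge0$ is a fixed bump function on $(0,\frac1{10})$. Its mean is $O(b^{-A})$ for every $A$. Let $\varphi_*(t)=\int\varphi(t+t')\varphi(t')\,dt'$. For the roof $\tau_\xi$,
\[
e^{-ibT}\!\int\Phi\circ X^T\cdot\bar\Phi\,d\mu=\frac1{\int\tau_\xi\,d\nu}\sum_k\int B\cdot B\circ(f')^k\,e^{-ibS_k\tau_\xi}\,\varphi_*(T-S_k\tau_\xi)\,d\nu .
\]
Average this over $T\in[Qp/2,2Qp]$, and over $\xi$ with a smooth compactly supported density. Where $S_k\Psi\ge1$, the phase is linear in $\xi$ with slope at least $b^{1/2}$ in modulus, and the amplitude has bounded derivatives in $\xi$. These orbits contribute $O(b^{-A})$ for every $A$. For all other orbits the phase factor has real part at least $\frac12$, by~\eqref{eq:phase}.

By (b), the term $k=Qp$ alone contributes at least $e^{-C_3p-Qp/5j}$, with $C_3$ independent of $Q$. Also $\|\Phi\|_{\cC^1}\le e^{C_3p}$ for a suitable such $C_3$, while $e^{-T/j}\le e^{-Qp/2j}$. So if $Q$ and then $n$ are large, some $T$ and $\xi$ satisfy~\eqref{eq:fail}, with a factor $2$ to spare.

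\step{Step 6: richness}
Let $\cO'$ be the $\cC^r$ ball of radius $e^{-n^2}$ around $(f',\tau_\xi)$. The coding map is Lipschitz in $f$, so $\rho_{\Phi,\bar\Phi}(T)$ is Lipschitz in the pair with constant $e^{O(n)}$. Thus~\eqref{eq:fail} holds on $\cO'$, and $\overline{\cO'}\subset\cO$ for large $n$.

Mollifying the shear of Step~1, we find a $\cC^\infty$ pair $(\hat f,\hat\tau)$ such that $(\hat f^\vartheta,\hat\tau)\in\cO'$ for $\vartheta\in I=[-e^{-2n^2},e^{-2n^2}]$, and $\hat f=f$ outside the $2n^{-1/2r}$-neighbourhoods of the auxiliary fixed points.

An orbit of $f^\vartheta$ enters these neighbourhoods only during a run of at least $c\log n$ equal non-zero special letters, where $c$ depends only on the model. By~\eqref{eq:gibbs}, such a run meets $[-Cn^3,Cn^3]$ with probability $O(n^{3-c\beta})$. This tends to zero if $\beta>3/c$. When there is no such run, $f^\vartheta$ and $\hat f^\vartheta$ share an orbit segment over this time interval. For large $C$, their cocycle products over $[0,n^3]$ then have norms with ratio $1+o(1)$. Hence, uniformly on $I$,
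\[
\chi_{n^3}(\hat f^\vartheta)\ge\chi_{n^3}(f^\vartheta)-o(1)\ge\chi(f^\vartheta)-o(1).
\]
By Lemma~\ref{lem:rot}(1) at time $n^3$, and since $0$ is a Lebesgue point, the mean of $\chi(\hat f^\vartheta)$ over $I$ is at least $\chi(f)-o(1)$. This exceeds $-\lambda-\delta$ for large $n$, so $\cO'$ is rich.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Every non-empty open set $\cO\subset\cV$ is rich when $\beta$ is large enough. To see this, take a $\cC^\infty$ pair in $\cO$ and an interval $I$ on which $(f^\vartheta,\tau)\in\cO$. Choose $n$ with $\frac1n\log(Cn/|I|)<\delta/2$. As $\beta\to\infty$, the quantity $\chi_n(f^\vartheta)$ tends to $\frac1n\log\|A^n_{f^\vartheta}(0^\infty)\|\ge-\lambda-O(\eta)$. Since $\eta\ll\delta$, Lemma~\ref{lem:rot}(1) gives richness.

Fix such a $\beta$, and apply Proposition~\ref{prop:step} for $j=1,2,\dots$ in turn. The nested sets have a common $\cC^r$ pair in $\cO$. It satisfies an inequality~\eqref{eq:fail} for every $j$, so the Gibbs measure given by $\nu_\beta$ does not mix exponentially. Such pairs are therefore dense in $\cV$.

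Let $d=4$. Since $f_0$ is isotopic to the inclusion, its suspension with roof $\tau_0$ is realised by a smooth flow on $\bR^3\times\mathbb T\subset\bR^4$. Place a trapping neighbourhood of the attractor, with smooth boundary, in a chart of $M$. Extend the field to the complement as a gradient-like field of a Morse function. The result has a hyperbolic chain recurrent set, so it belongs to $\cA^r(M)$. Let $\cU$ be a neighbourhood of it in which the return map and return time to $\cN$ form a pair in $\cV$.

Let $X\in\cU$ be $\cC^\infty$, with pair $(f,\tau)$. Any $\cC^r$-close pair $(f',\tau')$ is realised by a $\cC^r$-close field. Indeed, it suffices to insert the straight-line isotopy from the identity to $f^{-1}\circ f'$, and a change of speed, in the flow box between the times $\frac14$ and $\frac12$. Smooth fields are dense in $\cU$, so the theorem follows for $d=4$.

For $d\ge5$, start from the smooth field just constructed on $\mathbb S^4$. Embed $\mathbb S^4\times\bR^{d-4}$ in a chart of $M$, add a strong linear contraction in the second factor, and extend as before. By persistence of normally hyperbolic manifolds~\cite{HPS}, every $\cC^\infty$ field which is $\cC^r$-close to this one has an invariant $\cC^{r+1}$ graph over $\mathbb S^4$, which is $\cC^r$-close to the zero section. The field induced on $\mathbb S^4$ lies in the open set found above. Each of its $\cC^r$-small perturbations lifts to the graph and extends to a $\cC^r$-small perturbation on $M$. The theorem thus follows from the case $d=4$.
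\end{proof}

\end{document}
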